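# Monoidal categorification of quantum cluster algebras by shuffle bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every skew-symmetric quantum seed we attach an abelian monoidal category in which all quantum cluster monomials are classes of real simple objects. Its Grothendieck ring lies between the quantum cluster algebra and the upper quantum cluster algebra, and equals the latter whenever there is a reddening sequence. The simple classes form a positive basis that does not depend on the seed. In characteristic $p$ the construction extends to a large class of skew-symmetrizable seeds, including all those whose symmetrizers are powers of $p$. This proves the quantum positivity conjecture for that class in every rank.

## 1. Introduction

### 1.1. The problem and previous results

Fomin and Zelevinsky expected cluster monomials to belong to a canonical basis of any cluster algebra, labelled by $\mathbf g$-vectors [FZ, §7]. Hernandez and Leclerc [HL] proposed that this basis should consist of the simple objects of an abelian monoidal category. As in [KKKO], such a category is a *monoidal categorification* if its Grothendieck ring is the given algebra and every cluster monomial is the class of a *real* simple object, meaning one with simple tensor square.

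Monoidal categorifications have so far been constructed family by family:

- finite and acyclic skew-symmetric types [HL, N, KQ];
- unipotent cells of symmetric Kac–Moody type, and algebras arising from quantum affine algebras [KKKO, Q1, KKOP];
- the coherent Satake category of $GL_n$ [CW] and, recently, braid varieties and certain Coulomb branches [Br, Co].

For general seeds, the known results concern bases rather than categories. Classical Laurent positivity is due to Lee–Schiffler [LS] in the skew-symmetric case and to Gross–Hacking–Keel–Kontsevich [GHKK] in general; the latter also constructed theta bases. In the skew-symmetric quantum case, positivity is due to Davison [D], and positive theta bases to Davison–Mandel [DM]. Fei and Liu [FL] construct the common triangular basis whenever there is a reddening sequence.

Skew-symmetrizable quantum positivity is open in general. It is known in rank two and for unpunctured orbifolds [H]. Tang [T] deduces it in rank three from an announced theorem for mutation-acyclic seeds. One difficulty is that quantum greedy elements can have negative coefficients already in rank two [LLRZ].

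### 1.2. Results

We use the conventions of [BZ]. A quantum seed has an integer $m\times n$ exchange matrix $\tilde B=(b_{ij})$, with columns $b_1,\dots,b_n$, and a skew form $\Lambda$ on $\mathbb Z^m$ such that
$$\Lambda(b_i,\lambda)=d_i\lambda_i\qquad(1\le i\le n)$$
for positive integers $d_i$. In particular the $b_i$ are linearly independent. The quantum torus $\mathcal T$ has $\mathbb Z[v^{\pm1}]$-basis $X^\lambda$, with $X^\lambda X^\mu=v^{\Lambda(\lambda,\mu)}X^{\lambda+\mu}$. Let $\mathcal A\subseteq\mathcal U$ be the quantum cluster algebra and upper cluster algebra, with frozen variables inverted.

Let $\ell_i$ be the least common multiple of the $d_j$ over the connected component of $i$ in the mutable part of $\tilde B$. Put $w_{ij}=d_ib_{ij}/\ell_i=-w_{ji}$ for $i,j\le n$. Our hypothesis is:

> **(P)** There is a prime $p$ such that all $w_{ij}$ lie in $\mathbb Z[1/p]$.

It holds for **every skew-symmetric seed**, for every seed of rank two, and whenever all ratios $d_i/d_j$ are powers of one prime. Fix an algebraically closed field $\Bbbk$ of characteristic $p$. If all $w_{ij}$ are integers, any characteristic is allowed.

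Write $[a]_+=\max(a,0)$. Under mutation at $k$, vectors $g\in\mathbb Z^m$ transform by the rule of [FZ, Conjecture 7.12]:
$$g'_k=-g_k,\qquad g'_i=g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+\quad(i\ne k).\tag{1}$$

**Theorem A.** *Assume (P). There is an abelian monoidal category $\mathcal C$, with objects of finite length, exact tensor product and a grading shift, and an injective homomorphism of $\mathbb Z[v^{\pm1}]$-algebras $\chi:K_0(\mathcal C)\to\mathcal T$ with the following properties.*

1. *Up to shift, the simple objects are indexed by a submonoid $\Theta\subseteq\mathbb Z^m$. Their characters have the form*
$$L_g=X^g+\sum_{0\ne\alpha\in\mathbb N^n}c_{g,\alpha}X^{g+\tilde B\alpha}.$$
2. *The set $\{L_g\}_{g\in\Theta}$ is independent of the seed, and its labels transform by (1). The structure constants of this basis, and its Laurent coefficients in every seed, lie in $\mathbb N[v^{\pm1}]$.*
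3. *Every quantum cluster monomial is the character of a real simple object, and $\mathcal A\subseteq\chi(K_0(\mathcal C))\subseteq\mathcal U$.*
4. *If the seed has a reddening sequence, then $\Theta=\mathbb Z^m$ and $\chi(K_0(\mathcal C))=\mathcal U$.*
5. *If every $\ell_i/d_i$ is $1$ or a power of $\operatorname{char}\Bbbk$, or if some seed is acyclic, then all $c_{g,\alpha}$ are invariant under $v\mapsto v^{-1}$.*

**Corollary B.** *Under (P), and in particular for every skew-symmetric quantum seed, $\mathcal U$ has a monoidal categorification if $\mathcal A=\mathcal U$ or if there is a reddening sequence.*

This includes the seeds of double Bruhat cells of simple Lie groups of every type, simply laced or not, since they have reddening sequences [SW].

**Corollary C.** *Under (P), every quantum cluster variable has Laurent coefficients in $\mathbb N[v^{\pm1}]$ in every seed.*

Theorem A and Corollary B are new already for skew-symmetric seeds. For such seeds Corollary C is Davison's theorem, which here receives an elementary proof. We do not settle the cases where (P) fails (see Remark 4.3). We also do not claim that every real simple object is a cluster monomial.

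### 1.3. Sources of the ideas

The algebra we use is a weighted version of the spherical part of the Kontsevich–Soibelman shuffle algebra [KS]. Gaiotto, Grygoryev and Li [GGL] introduced its framed bimodules for quivers. They conjectured, with evidence from examples, that these describe the monoidal category of line defects, and suggested looking for a comodule structure on them.

We supply such a structure in the form of skew derivations. The resulting freeness lemma is the standard argument for Hopf modules. The main step, Theorem 4.1, rests on the duality $\mathrm{Gr}(r,N)\cong\mathrm{Gr}(N-r,N)$, familiar from reflection functors and Seiberg duality. The description of quantum mutation by a dilogarithm is from [FG]. Section 5 adapts an argument of Qin [Q2].

## 2. Shuffle algebras

### 2.1. Kernels

Fix $g\in\mathbb Z^m$. A *particle* is either a variable of some colour $i\in\{1,\dots,n\}$ or a single extra symbol $*$. A variable of colour $i$ has weight $b_i$ and polynomial degree $\operatorname{pdeg}=2d_i$. The symbol $*$ has weight $g$.

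A *kernel* assigns to each ordered pair of distinct particles a function $\zeta(x,y)$, given by a formula depending only on their colours, as follows.

- For equal colours, $\zeta(x,y)=\pm1/(x-y)$.
- For different colours, $\zeta(x,y)$ is a homogeneous polynomial with $\zeta(x,0)\neq0\ne\zeta(0,y)$. Its leading coefficient in either variable is therefore a nonzero constant.
- $\zeta(x,*)$ and $\zeta(*,x)$ are nonzero monomials in $x$.

For sets of particles put $\zeta(Y,Z)=\prod_{y\in Y,z\in Z}\zeta(y,z)$.

For $\alpha\in\mathbb N^n$, let $S_\alpha$ be the space of polynomials over $\Bbbk$ in $\alpha_i$ variables of each colour $i$, symmetric in each colour. Put $S=\bigoplus_\alpha S_\alpha$. Let $S^*$ be a second copy of $S$, whose elements are regarded as functions of particle sets that also contain $*$. On $\mathbf S=S\oplus S^*$ define
$$(F\star G)(Z)=\sum_{Z=Z_1\sqcup Z_2}F(Z_1)G(Z_2)\zeta(Z_1,Z_2),$$
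summing over decompositions of the appropriate types; thus $S^*\star S^*=0$. As usual, the simple poles cancel by symmetry and the product is associative.

Let $e_i(f)$ denote $f\in\Bbbk[x]$ in one variable of colour $i$, and let $\xi\in S^*$ be the function $1$ of $\{*\}$. We call these elements *letters* and their products *words*. Define
$$R=\text{the subalgebra generated by the }e_i(f),\qquad M_g=R\star\xi\star R,\qquad\mathbf R=R\oplus M_g.$$
Let $R_+$ be the augmentation ideal of $R$. Rescaling the functions $\zeta$ by nonzero constants rescales each word, so it does not change the subspace $\mathbf R$.

A homogeneous function $F(Z)$ has weight $\sum_{z\in Z}\operatorname{wt}z$. If $Z$ has $\alpha_i$ variables of colour $i$, put
$$\deg F=\operatorname{pdeg}F-\tfrac12\sum_{y\ne z\in Z}\operatorname{pdeg}\zeta(y,z)+\sum_i\alpha_id_i,\tag{2}$$
where the first sum is over ordered pairs. Suppose that
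$$\operatorname{pdeg}\zeta(y,z)-\operatorname{pdeg}\zeta(z,y)=2\Lambda(\operatorname{wt}y,\operatorname{wt}z).\tag{3}$$
Then $\deg(F\star G)=\deg F+\deg G+\Lambda(\operatorname{wt}F,\operatorname{wt}G)$.

### 2.2. Derivations and freeness

For a new variable $z$ of colour $i$, define
$$(H_i(z)F)(Z)=F(Z)\frac{\zeta(z,Z)}{\zeta(Z,z)},\qquad(\partial_i(z)F)(Z)=\frac{F(Z\cup z)}{\zeta(Z,z)},$$
expanded in $\mathbf S((z^{-1}))$. If $F$ has no variable of colour $i$, set $\partial_i(z)F=0$. The product formula gives
$$H_i(F\star G)=H_iF\star H_iG,\qquad\partial_i(F\star G)=\partial_iF\star H_iG+F\star\partial_iG.\tag{4}$$
Hence the coefficients of these operators preserve $R$ and $M_g$.

For $J\subseteq\{1,\dots,n\}$, let $R^J$ be generated by the $e_j(f)$ with $j\in J$. A *Leibniz module* over $R^J$ is a right module $M$ with:

- a real grading, bounded below, in which each $e_j(f)$ has degree one;
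- linear maps $\partial_j(z):M\to M((z^{-1}))$, for $j\in J$, satisfying $\partial_j(ua)=\partial_j(u)H_j(a)+u\,\partial_j(a)$.

**Lemma 2.1.** *A Leibniz module $M$ is free. Any homogeneous lift of a basis of $\overline M=M/MR^J_+$ is a basis of $M$.*

*Proof.* The lifts $u_\beta$ generate $M$ by graded Nakayama. Suppose $\sum u_\beta a_\beta=0$ is a nontrivial relation. Grade $R^J$ by the number of variables, and let $r$ be minimal such that some component $a_\beta^{(r)}$ is nonzero.

Apply $\partial_{j_1}(z_1)\cdots\partial_{j_r}(z_r)$ and reduce modulo $MR^J_+$. Each $\partial_j$ removes one variable and $H_j$ removes none. So a term survives only if all $r$ derivations act on some $a_\beta^{(r)}$. By independence of the $u_\beta$ in $\overline M$,
$$\partial_{j_1}(z_1)\cdots\partial_{j_r}(z_r)\,a^{(r)}_\beta=0$$
for all $\beta$ and all $j_1,\dots,j_r\in J$. The left side is an expansion of $a^{(r)}_\beta(z_1,\dots,z_r)/\prod_{s<t}\zeta(z_s,z_t)$. Thus every $a_\beta^{(r)}$ vanishes, a contradiction. ∎

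The opposite kernel $\zeta(y,x)$ gives the opposite algebra. So the coefficients of
$$(\partial^{\rm op}_i(z)F)(Z)=F(Z\cup z)/\zeta(z,Z)$$
also preserve $\mathbf R$, and Lemma 2.1 has a left-handed version.

### 2.3. The kernel of a seed

For $x$ of colour $i$ put $\hat x=x^{\ell_i/d_i}$. Take $\zeta(x,y)=1/(x-y)$ for equal colours. For $y$ of colour $j\ne i$ take
$$\zeta(x,y)=(\hat x-\hat y)^{[w_{ij}]_+}.\tag{5}$$
Fractional powers are defined by unique $p$-th roots. If $w_{ij}=a/p^s>0$ in lowest terms, then $p^s$ divides $\ell_i/d_i$ and $\ell_j/d_j$, because $b_{ij}$ and $b_{ji}$ are integers. So (5) is a polynomial, monic of degree $[b_{ij}]_+$ in $x$.

For all $i,j$, with $z$ of colour $i$ and $y$ of colour $j$, we now have
$$c_{ij}(z,y):=\zeta(z,y)/\zeta(y,z)=\pm z^{b_{ij}}(1+O(z^{-1})).$$
Choose characters $\kappa_i:\mathbb Z^m\to\Bbbk^\times$ with $\kappa_i(b_j)$ equal to this sign. They exist because the $b_j$ are independent and $\Bbbk^\times$ is divisible. Finally put
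$$\zeta(x,*)=\kappa_i(g)x^{[g_i]_+},\qquad\zeta(*,x)=x^{[-g_i]_+}.$$
This kernel satisfies (3). From now on $R$ and $M_g$ refer to it.

## 3. The category

Let $\mathcal V$ be the category of vector spaces $V$, graded by weight $\lambda\in\mathbb Z^m$ and by degree in $\mathbb Z$, equipped with linear maps $H_i(z),\partial_i(z):V\to V((z^{-1}))$ for $1\le i\le n$. Giving $z$ degree $2d_i$, we require on the weight space $V_\lambda$:

- $H_i(z)$ preserves weight, has degree $2d_i\lambda_i$, and equals $\kappa_i(\lambda)z^{\lambda_i}(1+O(z^{-1}))$;
- $\partial_i(z)$ lowers weight by $b_i$ and has degree $d_i(\lambda_i-1)$.

No further relations are imposed. Morphisms preserve both gradings and commute with the operators.

On a tensor product, weights add, and we put
$$\deg(u\otimes u')=\deg u+\deg u'+\Lambda(\operatorname{wt}u,\operatorname{wt}u').$$
The operators act by $H_i\otimes H_i$ and $\partial_i\otimes H_i+1\otimes\partial_i$. They have the required degrees because $\Lambda(b_i,\lambda)=d_i\lambda_i$. Thus $\mathcal V$ is an abelian monoidal category. By (2)–(4), $R$ is an algebra in $\mathcal V$ and each $M_g$ is an $R$-bimodule in $\mathcal V$.

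**Definition.** $\mathcal C$ is the category of $R$-bimodules in $\mathcal V$ that are finitely generated as right modules. Its tensor product is $\otimes_R$.

Fix a linear function $\operatorname{ht}:\mathbb Z^m\to\mathbb Q$ with $\operatorname{ht}(b_i)=1$ for all $i$. Let $\widehat{\mathcal T}$ be the ring of series $\sum c_\lambda X^\lambda$, with $c_\lambda\in\mathbb Z((v))$, supported on a finite union of sets $\mu+\tilde B\mathbb N^n$. For a bigraded space write $\operatorname{ch}V=\sum\dim V_\lambda^s\,v^sX^\lambda$.

Graded by $\operatorname{ht}$, all objects of $\mathcal C$ and all $M_g$ are Leibniz modules over $R$. Put
$$\chi(M)=\operatorname{ch}\overline M,\qquad L_g=\chi(M_g)\in\widehat{\mathcal T},\qquad\Theta=\{g:M_g\in\mathcal C\}.$$
By Lemma 2.1,
$$\operatorname{ch}M_g=L_g\cdot\operatorname{ch}R,\tag{6}$$
and $g\in\Theta$ exactly when $L_g\in\mathcal T$. By construction $L_g$ has nonnegative coefficients and has the form stated in Theorem A(1). It does not depend on the $\kappa_i$.

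**Proposition 3.1.** *The category $\mathcal C$ is abelian and monoidal, its objects have finite length, and its tensor product is exact. Its simple objects are the degree shifts of the $M_g$ with $g\in\Theta$. The map $\chi$ is an injective algebra homomorphism on $K_0(\mathcal C)$, and $\Theta$ is a monoid.*

*Proof.* A quotient of an object of $\mathcal C$ lies in $\mathcal C$, so it is free as a right module. Hence every subobject is a direct summand as a right module, and is finitely generated. So $\mathcal C$ is abelian and its short exact sequences split over $R$ on the right.

It follows that $M\mapsto\overline M$ is exact, that $\dim\overline M$ bounds the length of $M$, and that $\otimes_R$ is exact in both variables. Since $M\otimes_RN\cong\overline M\otimes\overline N\otimes R$ as graded right modules, $\mathcal C$ is closed under $\otimes_R$ and $\chi$ is multiplicative.

Iterated derivations take any nonzero homogeneous element of $M_g$ to a nonzero multiple of $\xi$, as in Lemma 2.1. Hence $M_g$ is simple.

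Conversely, let $N\in\mathcal C$ be simple, and let $g$ be a weight of $N$ of minimal height. Its weight space is finite-dimensional; choose a nonzero vector $\eta$ in it of maximal degree. Then $\partial_i(z)\eta=0$. Also $H_i(z)\eta=\kappa_i(g)z^{g_i}\eta$, since the other coefficients of $H_i(z)$ raise degree.

So the bimodule $R\otimes\Bbbk\eta\otimes R$ in $\mathcal V$ surjects onto $N$ and onto a shift of $M_g$. It is generated by its one-dimensional weight space of weight $g$, and therefore has a unique simple quotient. Thus $N$ is a shift of $M_g$.

The $L_g$ have distinct leading monomials, so $\chi$ is injective. For $g,h\in\Theta$, the product $L_gL_h$ is a nonnegative combination of shifted simple characters. Its leading monomial can only come from $L_{g+h}$, so $g+h\in\Theta$. ∎

If $g_i\ge0$, then
$$e_i(f)\star\xi=\kappa_i(g)\,\xi\star e_i(x^{g_i}f).\tag{7}$$
Consequently
$$L_g=X^g\qquad\text{if }g_1,\dots,g_n\ge0.\tag{8}$$

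## 4. Mutation

Fix $k\le n$ and use primes for the mutated seed. Let $\varepsilon_i$ be the standard basis of $\mathbb Z^m$. Define a linear map $\tau$ by $\tau\varepsilon_k=-\varepsilon_k+[-b_k]_+$ and $\tau\varepsilon_i=\varepsilon_i$ for $i\ne k$. Then $\Lambda'=\tau^*\Lambda$ by [BZ], so $\tau$ induces an isomorphism $\mathcal T'\to\mathcal T$. The mutation rules give
$$\tau b'_k=-b_k,\qquad\tau b'_j=b_j+[b_{kj}]_+b_k\ \ (j\ne k),\qquad\tau g'=g+[g_k]_+b_k.\tag{9}$$
For $i,j\ne k$ they also give
$$w'_{ij}=w_{ij}+[-b_{ki}]_+[w_{kj}]_+-[-b_{kj}]_+[w_{ki}]_+,\tag{10}$$
so (P) is preserved by mutation.

A *slice* of a series supported on $g+\tilde B\mathbb N^n$ is the sum of its terms $X^{g+\tilde B\alpha}$ with prescribed $(\alpha_j)_{j\ne k}$. Put
$$\mathbb E=\prod_{s\ge0}\bigl(1+v^{(2s+1)d_k}X^{b_k}\bigr).$$

**Theorem 4.1.** *For every $g\in\mathbb Z^m$, each slice of $L'_{g'}$ has finite support, and*
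$$L_g=\mathbb E\,\tau(L'_{g'})\,\mathbb E^{-1}.$$

The proof has four steps. For multisets write $(I|C)=\prod_{x\in I,\,y\in C}(x-y)$.

### Step 1. An unreduced mutated kernel

Let $x$ have colour $k$, and let $y$ be any particle not of colour $k$, possibly $*$. After rescaling the kernel we can write
$$\zeta(x,y)=(x|V_y),\qquad\zeta(y,x)=(W_y|x),$$
where $V_y$ and $W_y$ are multisets of roots in an algebraic closure. If $y$ has weight $\lambda$, their sizes are $[\lambda_k]_+$ and $[-\lambda_k]_+$. In particular, **at least one of $V_y$ and $W_y$ is empty**.

Define a kernel $\tilde\zeta$ by keeping the factor for two particles of colour $k$ and setting
$$\tilde\zeta(x,y)=(x|W_y),\qquad\tilde\zeta(y,x)=(V_y|x),\qquad\tilde\zeta(y,y')=\zeta(y,y')\,(W_y|V_{y'}).$$
Let $\tilde{\mathbf R}\subseteq\tilde{\mathbf S}$ be its algebras, with weights $b'_i$ and $g'$.

We claim that $\tilde{\mathbf R}\cong\mathbf R'$ as bigraded spaces, separately for each type of particle set. If $y,y'$ have the same colour, then $(W_y|V_{y'})=1$. Suppose they have different colours $i,j$. Each $x\in W_y$ satisfies $\hat x=\hat y$, so up to a nonzero constant
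$$\tilde\zeta(y,y')=(\hat y-\hat y')^{a_{ij}},\qquad a_{ij}=[w_{ij}]_++[-b_{ki}]_+[w_{kj}]_+.$$
By (10), $a_{ij}-a_{ji}=w'_{ij}$. Similarly, $\tilde\zeta(y,*)$ and $\tilde\zeta(*,y)$ are monomials with exponents
$$[g_i]_++[b_{ik}]_+[g_k]_+\qquad\text{and}\qquad[-g_i]_++[-b_{ik}]_+[-g_k]_+,$$
whose difference is $g'_i$.

Thus, up to constants, $\tilde\zeta$ is obtained from $\zeta'$ by multiplying the two factors of each unordered pair of particles by a common nonzero polynomial. Multiplication by the product of these polynomials is injective and preserves the degree (2). It sends each word to a nonzero multiple of the corresponding word. This proves the claim.

### Step 2. Two presentations of one ring

Fix a set $Y$ of particles not of colour $k$. Put $V=\bigsqcup_{y\in Y}V_y$, $W=\bigsqcup_{y\in Y}W_y$ and $N=|V|$. Let $\mathcal O$ be the ring of polynomials in the variables of $Y$, symmetric in each colour. Then $P(x)=(x|V)$ lies in $\mathcal O[x]$.

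For $0\le r\le N$, let $G_r$ be the universal $\mathcal O$-algebra over which $P$ factors into monic polynomials of degrees $r$ and $N-r$. It is free of rank $\binom Nr$. Indeed, it is a base change of the ring of $\mathfrak S_r\times\mathfrak S_{N-r}$-invariant integer polynomials, viewed over the $\mathfrak S_N$-invariants.

Write $I$ and $C$ for the formal roots of the two factors. For $F\in\mathbf S$ with $r$ variables of colour $k$, and $\tilde F\in\tilde{\mathbf S}$ with $N-r$ of them, define
$$\rho(F)=F(I\cup Y)\in G_r,\qquad\tilde\rho(\tilde F)=\tilde F(C\cup Y)\in G_r.$$
Both maps are surjective, because either factor of $P$ determines the other.

*Checking identities.* If the elements of $V$ and $W$ are independent indeterminates, the corresponding ring $G_r$ embeds in the ring of functions on decompositions $V=I\sqcup C$ with $|I|=r$. So universal identities can be checked on subsets and then specialized. Since $G_r$ is free, we may also extend scalars to a field containing $Y$, $V$ and $W$. All formulas below are understood in this way.

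Multiplication by the Vandermonde determinant identifies the domain of $\rho$ with $\bigwedge^r_{\mathcal O}\mathcal O[x]$. Under this identification, $e_k(f)\star-$ is exterior multiplication by $fP$.

Put $E=R^{\{k\}}$. Taking $Y=\emptyset$ shows that $E=\bigwedge\Bbbk[x]$. Hence $\operatorname{ch}E=\mathbb E$, and $E$ contains the constant function $1_b$ of $b$ variables for every $b$.

For general $Y$, the quotient of the domain of $\rho$ by $E_+\star\mathbf S$ is $\bigwedge^r_{\mathcal O}(\mathcal O[x]/P)$. This is free of rank $\binom Nr$, and is zero for $r>N$. The map $\rho$ kills $E_+\star\mathbf S$, because $P$ vanishes on $I$. Comparing ranks gives the first equality in
$$\ker\rho=E_+\star\mathbf S,\qquad\ker\tilde\rho=\tilde{\mathbf S}\star E_+.$$
The second follows in the same way, since right multiplication by $e_k(f)$ in $\tilde{\mathbf S}$ is exterior multiplication by $\pm fP$.

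By Lemma 2.1, $\mathbf R$ and $\mathbf S/\mathbf R$ are free left $E$-modules, while $\tilde{\mathbf R}$ and $\tilde{\mathbf S}/\tilde{\mathbf R}$ are free right $E$-modules. Therefore
$$\mathbf R/E_+\mathbf R\cong\rho(\mathbf R),\qquad\tilde{\mathbf R}/\tilde{\mathbf R}E_+\cong\tilde\rho(\tilde{\mathbf R}).\tag{11}$$

### Step 3. The images agree

Put $\theta=(W|C)\in G_r$. It is not a zero divisor, since $\theta\cdot(W|I)=(W|V)$ is a nonzero element of $\mathcal O$. We prove
$$\theta\,\rho(\mathbf R)=\tilde\rho(\tilde{\mathbf R}).\tag{12}$$
Write $F\sim\tilde F$ if $\theta\rho(F)=\tilde\rho(\tilde F)$.

We use four operators on functions $\Phi$ of the subset $I$. For $f\in\mathcal O[x]$, put
$$(\mathsf a_f\Phi)(I)=\sum_{x\in I}\frac{f(x)\Phi(I-x)}{(I-x|x)},\qquad(\mathsf a'_f\Phi)(I)=\sum_{x\in C}\frac{f(x)\Phi(I+x)}{(x|C-x)}.$$
For $y\in Y$ put $V_0=V-V_y$ and $W_0=W-W_y$. For a function $\Phi$ on subsets of $V_0$, put
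$$(\mathsf b_y\Phi)(I)=(I|V_y)\,\Phi(I),\qquad(\mathsf b'_y\Phi)(I)=(V_y|C)\,\Phi(I-V_y).$$
These are taken to be zero unless $I\subseteq V_0$, respectively $C\subseteq V_0$; in the other cases the prefactor vanishes.

The unprimed operators preserve symmetric polynomials in $I$, and the primed ones preserve symmetric polynomials in $C$. So all four define linear maps between the universal rings, and they survive specialization.

Assume $F\sim\tilde F$. Let $\operatorname{Res}$ denote the coefficient of $z^{-1}$, and let $\tilde\partial_k$ be the derivation of $\tilde{\mathbf S}$. Let $e$ be a letter not of colour $k$, with value $f(y)$; if $e=\xi$, then $f=1$. Put $b=|V_y|$. We claim the following, where products on the left of $\sim$ are in $\mathbf S$ and those on the right are in $\tilde{\mathbf S}$:

$$\begin{aligned}
&\text{(i)}& F\star e_k(f)&\sim-\operatorname{Res}f(z)\tilde\partial_k(z)\tilde F,\\
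&\text{(ii)}& F\star e&\sim\pm\tilde F\star1_b\star e,\\
&\text{(iii)}& \pm\operatorname{Res}f(z)\partial_k^{\rm op}(z)F&\sim e_k(f)\star\tilde F,\\
&\text{(iv)}& e\star1_b\star F&\sim e\star\tilde F.
\end{aligned}$$

*Proof of (i).* Since $(W|C)(W|x)=(W|C+x)$, the product formula gives $\theta\rho(F\star e_k(f))=\mathsf a_f(\theta\rho F)$. On the other side, suppressing $Y$,
$$(\tilde\partial_k(z)\tilde F)(C)=\frac{\tilde F(C+z)\,(C|z)}{(V|z)}=\frac{\tilde F(C+z)}{(I|z)}.$$
Multiplying by $f(z)$ and summing the residues at $z\in I$ gives $-\mathsf a_f(\tilde\rho\tilde F)$.

*Proof of (ii).* Here and in (iv), $y$ runs over the particles of $Y$ of the same colour as $e$. If $I\subseteq V_0$, then $C=C_0\sqcup V_y$ with $C_0=V_0-I$, and
$$(W|C)=(W_0|C_0)(W_0|V_y)(W_y|C).$$
Hence
$$\theta\rho(F\star e)=\sum_yf(y)\,\tilde\zeta(Y-y,y)\,(W_y|C)\,\mathsf b_y(\theta\rho F).\tag{13}$$
In $\tilde{\mathbf S}$ the element $1_b\star e$ is the function $f(y)$, because $b=0$ or $W_y=\emptyset$. So $\tilde\rho(\tilde F\star1_b\star e)$ equals
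$$\sum_yf(y)\,\tilde\zeta(Y-y,y)\sum_{\substack{C=C_1\sqcup C_2\\|C_2|=b}}\tilde F(C_1)\,\frac{(C_1|W_y)(V_0|C_2)}{(C_1|C_2)}.$$
Only $C_2=V_y$ contributes. Then $(V_0|C_2)/(C_1|C_2)=(I|V_y)$ and $(C_1|W_y)=\pm(W_y|C)$, with a sign depending only on cardinalities. Up to this sign we obtain (13) with $\tilde\rho\tilde F$ in place of $\theta\rho F$.

*Proof of (iii).* With $h(x)=f(x)(x|W)$, we have
$$\tilde\rho(e_k(f)\star\tilde F)=\mathsf a'_h(\theta\rho F)=\pm\theta\,\mathsf a'_f(\rho F).$$
Also $(\partial_k^{\rm op}(z)F)(I)=F(I+z)/(z|C)$. Multiplying by $f(z)$ and summing the residues at $z\in C$ gives $\mathsf a'_f(\rho F)$.

*Proof of (iv).* Since one of $V_y$, $W_y$ is empty, $(W_y|V_0)=(W_y|I)(W_y|C)$. Therefore
$$\begin{aligned}\tilde\rho(e\star\tilde F)&=\sum_yf(y)\,\tilde\zeta(y,Y-y)\,\mathsf b'_y(\theta\rho F)\\&=\theta\sum_yf(y)\,\zeta(y,Y-y)\,(W_y|I)\,\mathsf b'_y(\rho F).\end{aligned}$$
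On the other side, $\rho(e\star1_b\star F)$ equals
$$\sum_yf(y)\,\zeta(y,Y-y)\sum_{\substack{I=I_1\sqcup I_2\\|I_2|=b}}F(I_1)\,\frac{(W_y|I_1)(I_2|V_0)}{(I_2|I_1)}.$$
Only $I_2=V_y$ contributes. Then $(I_2|V_0)/(I_2|I_1)=(V_y|C)$ and $(W_y|I_1)=(W_y|I)$. This proves (iv).

Now start from $1\sim1$ and build words by adding letters on the right. By (i) and (ii), every word of $\mathbf R$ with $r\le N$ is related to an element of $\tilde{\mathbf R}$. If some initial subword has $r>N$, the whole word lies in $E_+\star\mathbf S$ and is related to $0$. This proves $\subseteq$ in (12). Adding letters on the left and using (iii) and (iv) proves $\supseteq$.

### Step 4. Gradings

By (11) and (12), $\mathbf R/E_+\mathbf R\cong\tilde{\mathbf R}/\tilde{\mathbf R}E_+$. By (9), the weights correspond under $\tau$.

To compare degrees, put $r'=N-r$, and let $c$ be the contribution of $Y$ alone to the last two terms of (2), for the kernel $\zeta$. Then
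$$\begin{aligned}\deg F&=\operatorname{pdeg}F+c-d_kr(r'+|W|),\\ \deg\tilde F&=\operatorname{pdeg}\tilde F+c-d_k|W|N-d_kr'(r+|W|).\end{aligned}$$
Since $\operatorname{pdeg}\theta=2d_k|W|r'$, the isomorphism preserves degree.

Let $K$ and $K_g$ be the characters of $R/E_+R$ and $M_g/E_+M_g$. Put $K'=\tau^{-1}K$ and $K'_g=\tau^{-1}K_g$, and let $\mathbb E'$ be the analogue of $\mathbb E$ in the mutated seed. Freeness over $E$ and Step 1 give
$$\operatorname{ch}R=\mathbb EK,\qquad\operatorname{ch}M_g=\mathbb EK_g,\qquad\operatorname{ch}R'=K'\mathbb E',\qquad\operatorname{ch}M'_{g'}=K'_g\mathbb E'.$$
By (6),
$$L_g=\mathbb E\,K_gK^{-1}\,\mathbb E^{-1},\qquad L'_{g'}=K'_gK'^{-1}.$$
The slices of $K$ and $K_g$ have finite support because $0\le r\le N$, and the slice of $K$ with $Y=\emptyset$ is $1$. So each slice of $K_gK^{-1}$ is given by a finite expression, which commutes with $\tau^{-1}$. Theorem 4.1 follows. ∎

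**Corollary 4.2.** *We have $g\in\Theta$ if and only if $g'\in\Theta'$. In that case $L_g=L'_{g'}$ in the ambient skew field.*

*Proof.* We have $X^{b_k}X^\lambda=v^{2d_k\lambda_k}X^\lambda X^{b_k}$. So conjugation by $\mathbb E$ multiplies or divides $X^\lambda$ by $|\lambda_k|$ binomials $1+v^sX^{b_k}$. The homomorphism $u\mapsto\mathbb E\,\tau(u)\,\mathbb E^{-1}$ fixes $X^{\varepsilon_i}$ for $i\ne k$, and sends the new cluster variable to
$$X^{-\varepsilon_k+[-b_k]_+}+X^{-\varepsilon_k+[b_k]_+}.$$
This is the quantum exchange relation. Hence the homomorphism is the expansion of $\mathcal T'$ in $\widehat{\mathcal T}$.

Suppose $L'_{g'}\in\mathcal T'$. Then $L_g$ has finitely many nonzero slices and has coefficients in $\mathbb Z[v^{\pm1}]$. Each slice has finite support, by Theorem 4.1 for the reverse mutation. So $L_g\in\mathcal T$, and it equals $L'_{g'}$. The converse is symmetric. ∎

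**Proof of Theorem A(1)–(3).** Part (1) and positivity of the structure constants follow from Proposition 3.1. By Corollary 4.2, each $L_g$ with $g\in\Theta$ is a simple character for every seed. It therefore lies in $\mathcal U$ and is positive in every seed.

By (8), a quantum cluster monomial is a simple character for its own seed, hence for every seed. Its square is again a cluster monomial, so the corresponding object is real. ∎

**Remark 4.3.** Hypothesis (P) provides the kernel (5), whose shape survives the cancellation in Step 1. For an oriented $4$-cycle with $d=(1,2,1,3)$, two mutations create factors $x^2-y^2$ and $x^3-y^3$ in opposite directions. Neither divides the other in any characteristic, so this case needs a further idea.

## 5. Proof of Theorem A(4)

Let $t$ be our seed and $t'$ the end of a reddening sequence. We use two standard facts [Q2, §2.3]:

- the $\mathbf c$-vectors $c_j$ of $t'$ are nonzero and nonpositive;
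- the mutable parts of the $\mathbf g$-vectors of $t'$ are $-\varepsilon_1,\dots,-\varepsilon_n$, in some order.

The monoid $\Theta$ contains these $\mathbf g$-vectors and all vectors in (8). Hence $\Theta=\mathbb Z^m$, and the same holds in every seed.

Let $u\in\mathcal U$. By triangularity it has a unique formal expansion $u=\sum a_gL_g$ with labels in $\operatorname{supp}(u)+\tilde B\mathbb N^n$. We must show that the sum is finite.

*The coefficients $a_g$ are independent of the seed.* Consider one mutation at $k$. Choose a linear function $h$ with $h(b_k)=0$ and $h(b_j)=1$ for $j\ne k$, and use $h\circ\tau$ in the mutated seed. Mutation preserves the $h$-degree and negates the $k$-th exponent.

Hence the lowest $h$-component of $u$ is a finite combination of monomials of the two seeds with nonnegative $k$-th exponent. By (7), each such monomial is the lowest $h$-component of a simple character. Subtract these characters and repeat. This writes $u$ as a finite combination of simple characters plus a remainder of arbitrarily high $h$-degree, in both seeds at once. So the two expansions agree.

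*Finiteness.* Let $\psi$ be the linear map sending $\varepsilon_i$ to the label, in $t$, of the $i$-th variable of $t'$. The monomial $X_{t'}^\lambda$ expands in $\widehat{\mathcal T}$ as a power of $v$ times $X^{\psi\lambda}$, plus terms of greater height.

By [FZ, Propositions 3.9 and 3.13], and because $F$-polynomials have constant term $1$ [GHKK], $\psi$ sends the $j$-th column of $\tilde B_{t'}$ to $\tilde Bc_j$. This vector has negative height.

Let $g^\sharp$ be the label of $L_g$ in $t'$. The Laurent expansion of $L_g$ in $t'$ is positive and contains $X_{t'}^{g^\sharp}$. Comparing terms of least height in $t$ gives
$$\operatorname{ht}(g)\le\operatorname{ht}(\psi g^\sharp).$$
If $a_g\ne0$, then $g^\sharp\in\operatorname{supp}_{t'}(u)+\tilde B_{t'}\mathbb N^n$, so the right side is bounded above. Only finitely many points of $\operatorname{supp}_t(u)+\tilde B\mathbb N^n$ lie below a given height. Thus the expansion is finite. ∎

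## 6. Proof of Theorem A(5)

The bar involution does not depend on the seed [BZ], so in the acyclic case we may work in the acyclic seed. We construct a nondegenerate form on each weight space of $\overline M_g$ that pairs opposite degrees.

Let $\hat R$ be the shuffle algebra generated by the $e_i(f)$ with $f\in\Bbbk[x^{\pm1}]$. Each $R_\alpha$ is an ideal of the polynomial ring $S_\alpha$, and $\hat R_\alpha=R_\alpha[\pi^{-1}]$, where $\pi$ is the product of all the variables.

*First, $\hat R\cap S=R$.* In the acyclic case, order the colours so that $\zeta(x,y)=1$ whenever $x$ has the earlier colour. Then $R=S$.

In the other case, let $d$ be the least $d_j$ in the component of $i$. The translations $x\mapsto x+a^{d_i/d}$, for $x$ of colour $i$ and $a\in\Bbbk$, preserve the kernel on variables. They form an action of a connected algebraic group preserving $R_\alpha$, so they preserve each associated prime of $R_\alpha$. No orbit lies in $\{\pi=0\}$, so none of these primes contains $\pi$. This proves the assertion.

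*Next, residues detect $\overline M_g$.* Division by $\zeta(*,Z)$ embeds $M_g$ in $\hat R$ as a Leibniz module over $R$. The quotient is free, so $\overline M_g$ embeds in $\hat R/\hat RR_+$. For $s\ge0$ and $z$ of colour $i$, define
$$(r_{i,s}F)(Z)=\operatorname{res}_{z=0}\frac{z^sF(Z\cup z)}{\zeta(z,Z)}.$$
By the product formula these operators preserve $\hat R$. They commute with all $\partial_j$. They are right $R$-linear, because the terms in which $z$ belongs to a factor from $R$ are regular at $z=0$. Their common kernel is $\hat R\cap S=R$.

Thus $0\to R\to\hat R\to\bigoplus_{i,s}\hat R$ is an exact sequence of Leibniz modules. Its images and cokernels are free, so it remains exact modulo $R_+$. By induction on $|\alpha|$, an element of $\hat R_\alpha$ lies in $\hat RR_+$ if and only if all $|\alpha|$-fold compositions of the $r_{i,s}$ kill it.

*Finally, the form.* On $M_g$, let $\mathsf E_i(f)$ be left multiplication by $e_i(f)$, and put $\mathsf F_i(f)=\operatorname{Res}f(z)\partial_i(z)$. The $|\alpha|$-fold compositions of the $r_{i,s}$ equal those of the $\mathsf F_i(x^s)$ in reverse order. Indeed, both extract the same coefficients from $F/\prod_{a<b}\zeta(z_a,z_b)$, expanded in the region $z_1\ll z_2\ll\cdots$.

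The definitions give
$$[\mathsf F_i(f),\mathsf E_j(f')]=\delta_{ij}\operatorname{Res}f(z)f'(z)H_i(z),$$
$$H_i(z)\mathsf E_j(f)=\mathsf E_j(c_{ij}(z,\cdot)f)H_i(z),\qquad\mathsf F_j(f)H_i(z)=H_i(z)\mathsf F_j(c_{ij}(z,\cdot)f).$$
These relations are invariant under the anti-involution $\dagger$ that exchanges $\mathsf E$ with $\mathsf F$ and fixes $H$. For words $a,a'$ in the $\mathsf E_i(x^s)$ of the same weight, define the Shapovalov form by $a^\dagger a'\xi=\langle a,a'\rangle\xi$. It is computed from the relations by normal ordering, so it is symmetric. By the residue criterion, it descends to a nondegenerate form on each weight space of $\overline M_g$.

The operator $\mathsf E_i(x^s)$ on weight $\lambda$ and the operator $\mathsf F_i(x^s)$ on weight $\lambda+b_i$ both have degree $d_i(\lambda_i+2s+1)$. So $\langle a,a'\rangle\ne0$ forces $\deg(a\xi)+\deg(a'\xi)=0$. Hence each coefficient of $L_g$ is invariant under $v\mapsto v^{-1}$. This completes the proof of Theorem A. ∎
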